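# Chirally cosmetic surgeries along slopes of different absolute value

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if the $r$- and $r'$-surgeries on a nontrivial knot in $S^3$ are homeomorphic and $r'\ne\pm r$, then the knot is a $(2,n)$ torus knot and the slopes are those found by Mathieu and Rong. In particular, on any other knot with $\tau\neq0$, distinct slopes give non-homeomorphic manifolds.

## 1. Introduction

Write $K(r)$ for the $r$-surgery on a knot $K\subset S^3$, $\bar K$ for the mirror image, and $\cong$ for orientation-preserving homeomorphism. Surgeries along distinct slopes are *purely cosmetic* if $K(r)\cong K(r')$, and *chirally cosmetic* if $K(r)\cong-K(r')$.

Every amphichiral knot satisfies $K(r)\cong -K(-r)$. The positive torus knot $T(2,n)$ has the chirally cosmetic pairs
$$\{r,r'\}=\left\{\frac{2n^2k}{nk+1},\ \frac{2n^2k}{nk-1}\right\},\qquad k\ge1\text{ odd}.\tag{1}$$
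Up to mirroring, these are the only cosmetic surgeries on torus knots. See [Ma, Ro] and the appendix of [IIS1], where $k=2m+1$ and the proof includes $m=0$.

Ichihara, Ito and Saito [IIS1] asked whether any other knot has chirally cosmetic surgeries. The conjecture that none does is Problem 1.12(d) of the K3 list. Ren [Re] recently found chiral counterexamples, all with $r'=-r$. We prove the conjecture for every other pair of slopes.

**Theorem 1.** *Let $K\subset S^3$ be a nontrivial knot, and let $r,r'\in\mathbb Q$ with $r'\neq\pm r$. Then $K(r)$ and $K(r')$ are homeomorphic if and only if, after possibly replacing $(K,r,r')$ by $(\bar K,-r,-r')$, we have $K=T(2,n)$ for an odd $n\geq3$ and the slopes are as in (1).*

**Corollary 2.** *If $\tau(K)\ne0$ and $K$ is not $T(2,\pm n)$, then the manifolds $K(r)$, $r\in\mathbb Q$, are pairwise non-homeomorphic.*

The condition $\tau\neq0$ holds for all nontrivial positive knots, strongly quasipositive knots and L-space knots, and for all alternating knots of nonzero signature.

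**Previous results.** Ni and Wu [NW] proved that purely cosmetic slopes satisfy $r'=-r$. After further work [Ha, DLM], a proof that purely cosmetic surgeries do not exist was announced in [OA]; we do not use it. The new content of Theorem 1 is the orientation-reversing case, where the following was known.

- Cosmetic slopes of the same sign yield L-spaces (Ozsváth–Szabó [OS2, Theorem 1.6]).
- Numerical obstructions come from Casson invariants, finite type invariants and Floer ranks [IIS1, IIS2, Va].
- These obstructions settle particular families: genus one alternating knots [IIS1], alternating odd pretzel knots [Va], positive two-bridge knots [It1], and special alternating knots with many twist regions [It2]. They also exclude slopes of opposite signs on L-space knots [Va].
- The conjecture holds for hyperbolic knots with at most 15 crossings [FPS].

**Method.** We take a mixed second difference of the correction terms in the directions of the two surgery cores. This turns a cosmetic pair into a combinatorial object that we call a *matching* (§3). The comparison is related to the use of torsion in lens space surgery, as in [Ra].

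For slopes of opposite signs, a descent on matchings proves an inequality for Dedekind sums (§4). The parity of reduced Floer homology forces the reverse inequality (§5). Combining Floer ranks with the Casson–Walker invariant, as we do there, goes back to [NW, IIS2, Va]. For slopes of the same sign, the matching determines the slopes and the Alexander polynomial (§6). Twisted torsion then excludes hyperbolic knots (§7). No computer calculation is used.

## 2. Surgery formulas

Let $D(q,p)=12s(q,p)$, where $s(q,p)$ is the Dedekind sum. It depends only on $q$ modulo $p$, is odd in $q$, and is unchanged by inverting $q$ modulo $p$. For coprime $p,q>0$,
$$D(q,p)+D(p,q)=\frac pq+\frac qp+\frac1{pq}-3,\qquad |D(q,p)|\le D(1,p)=p-3+\frac2p.\tag{2}$$
For a knot in a homology sphere $Z$, put $a_2=\Delta''(1)/2$. The Casson–Walker invariant of its $p/q$-surgery is [BL]
$$\lambda(Z)+\frac qp\,a_2-\frac{D(q,p)}{24}.\tag{3}$$

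Floer homology is taken over $\mathbb F_2$. By [OS2, §9], in the form given in [Ha, BS], there are integers $\hat r\ge|\hat\nu|$ with
$$\dim\widehat{HF}(K(p/q))=q\hat r+|p-q\hat\nu|\qquad(p\neq 0,\ q>0).\tag{4}$$
Here $\hat r>0$ if $K$ is nontrivial, and $\hat\nu\ne0$ if $\tau(K)\neq0$. When $\hat\nu\ne0$, formula (4) distinguishes $K(r)$ from $\pm K(-r)$ for $r\ne0$. So Theorem 1 implies Corollary 2.

Let $V_0\ge V_1\ge\cdots$ be the invariants of [NW]. They satisfy $V_j-V_{j+1}\in\{0,1\}$ and vanish for $j\ge g(K)$. Let $p,q>0$, and let $f=d/2$ be half the correction term of $K(p/q)$. The $\mathrm{Spin}^c$ structures can be labelled by $i\in\mathbb Z/p$ so that $i\mapsto i+1$ is addition of the class $x$ of the surgery core, and for $0\le i<p$,
$$f(i)=f_0(i)-V_{\iota(i)},\qquad \iota(i)=\min\left(\Big\lfloor \frac iq\Big\rfloor,\Big\lceil\frac{p-i}q\Big\rceil\right),\qquad f_0(i+q)-f_0(i)=\frac{2i+1-p}{2p}.\tag{5}$$
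See [NW, Proposition 1.6] and [Wu, §4]. The last equation follows from the lens space recursion [OS1, Proposition 4.8]. By conjugation invariance, either orientation of the core may be used. The class $z=qx$ is a meridian of $K$.

By [NW], we may assume that the homeomorphism in Theorem 1 reverses orientation. The order $p>0$ of $H_1$ is the same for both slopes. After mirroring, we must therefore consider $q>q'\ge1$ and one of
$$K(p/q)\cong\bar K(p/q')\quad\text{(opposite signs)},\qquad K(p/q)\cong-K(p/q')\quad\text{(same sign)}.$$
Throughout, $\delta=q-q'$.

## 3. Matchings

A *sign sequence* is an odd function $\varepsilon:\mathbb Z+\frac12\to\{\pm1\}$ that equals $-1$ for all large arguments. Its *height* $H\ge-1$ is the largest odd integer with $\varepsilon(H/2)=1$. For an integer $l$, put
$$I_l=\mathbb Z+\tfrac{l-1}2,\qquad F_l(s)=\tfrac12\big(\varepsilon(s-\tfrac l2)-\varepsilon(s+\tfrac l2)\big)\quad(s\in I_l).$$
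For $l\ge1$, let $A$ be the support of $F_l$. The following properties are immediate.

- **(F1)** $F_l$ is even. On each residue class modulo $l$, its nonzero values read $1,-1,\dots,-1,1$.
- **(F2)** $\max A=S:=(H+l)/2$. If $F_l(s)=-1$, then $|s|\le(H-l)/2$.
- **(F3)** If $H<l$, then $A$ is a set of representatives of $I_l$ modulo $l$. For $s\in I_l\cap(0,l)$, exactly one of $s$ and $l-s$ lies in $A$. In particular, $A$ contains the *middle*, consisting of the $m:=l-H-1$ points with $|s|\le s_0:=(m-1)/2$.

Conversely, a finitely supported function $F$ satisfying (F1) comes from the sign sequence $\varepsilon(\sigma)=1-2\sum_{k\ge0}F(\sigma-\frac l2-kl)$.

**Definition.** Let $\theta=\pm1$ and $l^2qq'\equiv\theta\pmod p$. A *$\theta$-matching* for $(q,q')$, with modulus $p$ and multiplier $l$, is a pair of sign sequences with heights satisfying $qH<p$ and $q'H'<p$, such that
$$\sum_kF_l(s+kp)=\sum_kF'_l(s'+kp)\qquad\text{whenever } s,s'\in I_l\text{ and } lqs-s'\in pI_l.\tag{6}$$

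This condition depends only on $\pm l$ modulo $p$. Indeed $F_{-l}=-F_l$, and the substitution $(l,s,s')\mapsto(l+p,s+\frac p2,s'+\frac p2)$ adds $1$ to both sums. It preserves the condition on $s,s'$ because $(q-1)(p+1)$ is even. We call the matching *reduced* if $1\le l\le p/2$.

For a surgery $K(p/q)$, define a sign sequence as follows: for $\sigma>0$, set $\varepsilon(\sigma)=1$ exactly when $2q\sigma<p$ and $V_{\sigma-1/2}>V_{\sigma+1/2}$. Then $qH<p$. Write $\partial_vf(\mathfrak t)=f(\mathfrak t+v)-f(\mathfrak t)$. We have
$$\partial_xf\big(q(\sigma+\tfrac12)-1\big)=\frac\sigma p+\frac{\varepsilon(\sigma)}2\qquad(|\sigma|<p-H/2).\tag{7}$$

To see this, note from (5) that $\partial_z\partial_xf_0=1/p$ except at the label $-1$, where it is $1/p-1$. Also $\sum\partial_xf_0=0$. So $f_0$ contributes $\sigma/p-\frac12$ for $0<\sigma<p$. The function $\iota$ is invariant under $i\mapsto q-1-i$, and it increases exactly at the labels $qk$ with $0<(2k-1)q<p$. This gives (7).

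In particular, suppose $H<p/2$ and $1\le j\le p/2$. For $s\in I_j$ with $|s|\le p/2$,
$$\partial_{jz}\partial_xf(\mathfrak t)=\frac jp-F_j(s)\qquad\text{when}\quad p\,\partial_xf(\mathfrak t)\equiv s+\frac{p-j}2\pmod p.\tag{8}$$
This $\mathfrak t$ has label $q(s-\frac{j-1}2)-1$.

**Proposition 3.** *Suppose $K(p/q)\cong\theta K'(p/q')$, where $p\ge2$ and both sign sequences have height less than $p/2$. Then they form a reduced $\theta$-matching. The core class $y$ and meridian class $w=q'y$ of the second surgery can be oriented so that $y=lz$ and $\theta x=lw$.*

*Proof.* Orient $y$ so that $y=lz$ with $1\le l\le p/2$. Modulo $1$, the expression $B(v,v')=\partial_v\partial_{v'}f$ is constant and bilinear, and $B(x,z)=\theta B(y,w)=1/p$. Hence $l^2qq'\equiv\theta$ and $lw=\theta x$.

Take $\mathfrak t$ and $s$ as in (8), with $j=l$. Choose $|s'|\le p/2$ with $p\,\partial_yf(\mathfrak t)\equiv s'+\frac{p-l}2$. Apply (8) to the second surgery, at $(\mathfrak t,s')$ if $\theta=1$ and at $(\mathfrak t+x,-s')$ if $\theta=-1$. In both cases $\partial_x\partial_yf(\mathfrak t)=l/p-F_l'(s')$. Thus $F_l(s)=F'_l(s')$.

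By (5), $p\,\partial_zf(i)\equiv i+\frac{1-p}2$. Summing over $l$ steps gives $p\,\partial_yf(\mathfrak t)\equiv lqs-\frac{l(1+p)}2$. So $lqs-s'\in pI_l$. Both supports lie in $(-p/2,p/2)$, and (6) follows. ∎

All our matchings have $H,H'<p/2$. A reduced one gives an odd bijection $\psi:A\to A'$ between the supports, with $F_l'\circ\psi=F_l$. Let $\Sigma=\{(s,\psi(s))\}\subset\mathbb R^2$, with weights $F_l(s)$. Define
$$N=\frac{l^2qq'-\theta}p,\qquad a=\frac{lqs-s'}p,\qquad b=\frac{lq's'-\theta s}p=Ns-lq'a.$$
The functions $a$ and $b$ take values in $I_l$ on $\Sigma$. Two points have congruent values of $a$ modulo $l$ exactly when they have congruent values of $s'$. The same holds for $b$ and $s$. Hence each of $s,s',a,b$ meets every residue class of $I_l$ modulo $l$. We write $a(s)=a(s,\psi(s))$.

## 4. An inequality for Dedekind sums

In this section $\theta=1$. Put
$$E(p)=\frac{D(q',p)-D(q,p)}\delta.$$

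**Proposition 4.** *Let $q>q'\ge6$ and $q\ge8$. If a matching with modulus $p$ exists, then $E(p)\ge-\min(1,24/p)$.*

Since $pN\equiv-1\pmod q$, we have $D(p,q)=-D(N,q)$. So (2) gives
$$D(q,p)+D(q,N)=\frac{(p+N)(l^2q'+q)}{pN}-6.$$
Subtracting this from the analogous formula for $q'$,
$$E(p)+E(N)=(l^2-1)\left(\frac1p+\frac1N\right).\tag{9}$$
Call $p$ *special* if $q$ and $q'$ both divide $p-1$. In that case they both divide $N+1$, and (2) gives
$$E(p)=\frac{(p-1)^2}{pqq'}+\frac{p-1}p\ge0,\qquad E(N)=\frac{(N+1)^2}{Nqq'}-\frac{N+1}N\ge-1.\tag{10}$$

**Lemma 5 (descent).** *Let $q,q'\ge2$. A reduced matching with non-special modulus $p$ and multiplier $l$ yields a matching with modulus $N$ and multiplier $l$. If $l\le N/2$, the new set $\Sigma$ is the image of the old one under the linear isomorphism $(b,-a)$.*

*Proof.* Let $G(t)$ be the total weight of the points of $\Sigma$ with $b=t$, and let $G'(t)$ be the total weight of those with $a=t$.

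Order the points in one residue class of $s'$ modulo $l$ by increasing $s'$. Consecutive points have opposite weights, so by (F2) their $s$-coordinates differ by at most $H$. From one to the next, $a$ therefore changes by a multiple of $l$ that is less than $lqH/p<l$. So $a$ is nonincreasing. The values of $G'$ are thus sums of consecutive blocks of the sequence $1,-1,\dots,1$. Hence $G'$ satisfies (F1), and by symmetry so does $G$.

On $\Sigma$ we have $2p|a|\le lq(H+l)+H'+l$, so
$$pq'(2|a|-l)\le pN+lq'(qH+1-p)+(q'H'+1)\le pN+p.$$
Equality on the right would make $p$ special. Also $q'\nmid N$. Thus $q'(2|a|-l)<N$, and similarly $q(2|b|-l)<N$. These are the required height bounds.

The identity $lqb+a=Ns'$ gives (6) for $G,G'$. If $l\le N/2$, then $|a|,|b|<N/2$ on $\Sigma$. Each of $a,b$ then determines the other, so no points are merged. ∎

**Lemma 6 (rigidity).** *Let $q\ge8$ and $q'\ge6$. For a reduced matching with $lq>p$, the set $\Sigma$ lies on a line.*

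*Proof.* Since $H<p/q<l$, (F3) applies, and $\Sigma$ is a symmetric set of $l$ points. Suppose it is not collinear. Then $l\ge4$ and $p\ge2l+1$. Put $\eta=(l+H')/p$, so that
$$|\psi|\le\eta p/2,\qquad \eta<l/p+1/6<2/3.$$

**Step 1: the case $l=4$, $H\le1$, $\eta\ge1/3$.** Here $p\geq 9$ is odd. Also $6H'<p\le3(H'+4)$, so $H'\le3$. The positive elements of $2A$ are $1$ and $\sigma\in\{3,5\}$. Put $u=2\psi(1/2)$ and $v=2\psi(\sigma/2)$. Then $\sigma u-v$ is a nonzero multiple of $2p$. By (F3), one of $|u|,|v|$ lies in $\{1,7\}$ and the other in $\{3,5\}$.

This leaves $(p,|u|,H,H')=(13,5,1,1)$ or $(19,7,1,3)$. Now use $4q\equiv u$ and $4q'u\equiv1\pmod p$. In the first case $q,q'<13$, so $\{q,q'\}=\{2,11\}$. In the second case $3q'<19$, so $q'=2$. Both contradict the hypotheses.

**Step 2: the case $\eta\ge1/2$.** From $p\le2(l+H')$ we get $2H'<l$ and $4H<l+H'$. By Step 1, $l\ge5$. Thus $m\ge3$, with $m\geq4$ when $l$ is even, and $A'$ contains $1$ or $1/2$. Moreover,
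$$4H+H'+8<3l,\qquad\text{and for even }l,\quad 3H+2H'+11<3l.\tag{11}$$
The first inequality follows directly for $l\ge7$, and the second for $l\ge10$. For $l=5,6$ use $H,H'\le1$, and for $l=8$ use $H\le1$, $H'\le3$.

Let $u=\psi(1)$ or $u=2\psi(1/2)$, according to the parity of $l$. Then $\psi(s)\equiv us\pmod p$. In this step we may negate $\psi$, so assume $u>0$.

Suppose $u<(1-\eta)p$, which is automatic for odd $l$. Then $\psi$ increases by exactly $u$ between consecutive points of the middle. So $u(m-1)\le l+H'$, and (11) gives $u\le3$. Hence $uS\le\frac{15}{16}(p-1)$. The point with $\psi(s)\in\{1,\frac12\}$ must then satisfy $us=\psi(s)$, which forces $u=1$. So $\psi(s)=s$ on $A$, and $\Sigma$ is collinear.

Otherwise $l$ is even, and the odd integer $c=2u-p$ satisfies $|c|\le(2\eta-1)p<(1-\eta)p$. For $s\equiv\frac12\pmod2$ we have $\psi(s)\equiv p/4+cs/2\pmod p$, with equality on the middle. Evaluating near the ends of the middle gives
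$$|c|(m-3)\le2(l+H')-p\le2H'-1.$$
By (11), $|c|=1$. Then $|\psi|\ge(p-l-H)/4>1/2$ on $A$, contradicting $1/2\in A'$.

**Step 3: set-up for $\eta<1/2$.** Put $\gamma=lq/p>1$. Then $\gamma H<l$ and $\eta<1/6+\gamma/8$. We choose a positive integer $\alpha$, odd when $l$ is even, such that $\omega=\gamma-\alpha$ has $|\omega|<1/2$.

If $m\ge2$, take $\alpha=a(1)$ or $2a(1/2)$. If $m\le1$, take $\alpha=1$. Then $0<\omega<(m+1)/H$, and this bound is at most $2/5$ unless $(l,H)=(5,3)$. In that case the positive part of $A$ is $\{2,4\}$ or $\{3,4\}$. The first option gives $\psi(4)=2\psi(2)$, so it is collinear and is excluded. In the second, $3\omega$ and $4\omega$ are at distance less than $1/4$ from $\mathbb Z$, which rules out $\frac12\le\omega<\frac23$.

The integer $j(s)=a(s)-\alpha s$ satisfies $|\omega s-j(s)|\le\eta/2$. So $j$ is constant on each *run* of consecutive elements of $A$, and it vanishes on the middle. Non-collinearity means $j(S)\ne0$. Thus $H\geq1$ and
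$$|\omega|(m-1)\le\eta,\qquad|\omega|S\ge1-\eta/2.\tag{12}$$

**Step 4: the case $\alpha\ge2$.** Here $m\ge2$. Let $t$ be whichever of $(l\pm1)/2$ lies in $A$. Since $S<2t$, (12) forces $j(t)\ne0$. Hence $|\omega|(l+1)\ge2-\eta$. With (12), this gives $l+1>3(m-1)$, so $H\ge2m-3$. We also have
$$\alpha-\frac1{2m-2}<\gamma<1+\frac{m+1}H.$$
If $m$ is even, then $\alpha\ge3$, and these inequalities force $(l,H)=(4,1)$. Then $5\eta\ge2-\eta$, so Step 1 applies.

If $m$ is odd, they force $m=3$, $\alpha=2$, $|\omega|<1/4$ and $H\in\{3,5\}$. For $H=3$ we have $l=7$, $t=4$ and $a(4)\in\{7,9\}$. This is congruent modulo $7$ to $a(0)$ or $a(1)$, which is impossible. For $H=5$ we have $S=7$ and $|\omega|>1/5$. Then $|\omega|S\in(\frac75,\frac74)$ is too far from $\mathbb Z$.

**Step 5: the case $\alpha=1$.** Here $0<\omega H<m+1$. Let $\rho$ be the length of the last run of $A$. The map $a$ translates this run by $j(S)\ge1$, so its image reaches at least $S+1=l-s_0$.

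The set $a(A)$ is a symmetric set of representatives modulo $l$ containing the middle. It therefore avoids $[l-s_0,l+s_0]$, and when $m=0$ it cannot contain both $l\pm\frac12$. So the translated run lies entirely above $l+s_0$, that is, $j(S)\ge m+\rho$. On the other hand,
$$j(S)\le\omega(H+s_0+1)+\eta/2<m+1+\eta+\omega<m+2.$$
Thus $\rho=1$, and (F3) gives $s_0+2\in A$.

Suppose $j(s_0+2)=0$, so that $\omega(s_0+2)\le\eta/2$. The points $t\in I_l$ with $\eta/2<\omega t<1-\eta/2$ form a nonempty interval $[t_0,t_1]\subset(0,S)$ disjoint from $A$. So $[l-t_1,l-t_0]$ lies in a run of $A$. We have
$$0\le\omega\big(S-(l-t_0)\big)=\omega(t_0-1-s_0)\le(\eta+\omega)/2<1-\eta,$$
so $j=j(S)$ on this run. Therefore $\omega(S-(l-t_1))\le\eta$. But this number equals $\omega(t_1+1)-\omega(s_0+2)\ge1-\eta$, a contradiction.

Hence $j(s_0+2)\geq1$, so $\omega(m+3)\ge2-\eta$. There are three cases.

- If $m=0$, this contradicts $\omega<1/2$.
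- If $m=1$, then $\eta<\frac16+\frac3{16}$ gives $\omega>2/5$. So $l=5$ and $2\in A$, which was excluded in Step 3.
- If $m\ge2$, then $\omega\le\eta<\frac7{24}+\frac\omega8$ gives $\eta<1/3$. By (12), $\omega(m+3)\le5\eta<2-\eta$, a contradiction. ∎

**Lemma 7.** *Proposition 4 holds for a reduced matching with $l\ge2$ and $\Sigma$ collinear.*

*Proof.* Let $(c,ec')$, with $c,c'>0$ and $e=\pm1$, be the primitive vector parallel to $\Sigma$ in the lattice $\{(s,s')\in\mathbb Z^2:s'\equiv lqs\pmod p\}$. Write
$$p\alpha=lqc-ec',\qquad p\beta=lq'c'-ec.$$
Since $s,s',a,b$ meet all residues modulo $l$, the integers $c,c',\alpha,\beta$ are prime to $l$. Primitivity gives $\gcd(c,\alpha)=\gcd(c',\beta)=1$. Also
$$c(l-1)\le H+l<p,\qquad c'(l-1)\le H'+l<p,$$
so $\alpha,\beta\ge1$.

*Either $c=1$, or $\alpha=1$, or $\{l,c,\alpha\}=\{2,3,5\}$.* Otherwise $\chi=1-\frac1l-\frac1c-\frac1\alpha\ge\frac1{42}$. Put $\rho=lc/(lc-l-c)$, so that $(l-1)\rho>l$. From $qH\le p-1$ we get $c'\ge p\alpha-lqc\ge p(\alpha-\rho)+\rho$. Hence
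$$H'/p>(l-1)(\alpha-\rho)>l\alpha\chi.$$
The last quantity exceeds $1/6$ unless $\{l,\alpha\}=\{2,3\}$. In that case $c\ge7$, and the middle quantity is at least $2/11$. Either way $H'<p/6$ fails. The same alternative holds for $(l,c',\beta)$.

Let $Z$ be the Seifert homology sphere with multiplicities $l,c,\alpha$, oriented so that fibres link positively. It is $S^3$ or the Poincaré sphere. Put $\pi=-\lambda(Z)$, which is $0$ or $1$ respectively. Let $J,J'$ be distinct fibres of multiplicities $\alpha,c$. They have linking number $l$, and the regular fibre has slope $lc/\alpha$ on $J$.

Let $Y_0$ be the $p/q$-surgery on $J$. Its new fibre has multiplicity $c'$. The knot $J'$ generates $H_1(Y_0)$ and has self-linking $-l^2q/p$ modulo $1$. Since $l^2qq'\equiv1$, it is the core of a $p/q'$-surgery on a knot in some homology sphere $Z'$. The fibre slope of that knot is $lc'/B$, where $|pB-lq'c'|=c$. As $p\nmid2c$, we have $B=\beta$. So $Z'$ is the positively oriented Seifert homology sphere with multiplicities $l,c',\beta$. Put $\pi'=-\lambda(Z')\in\{0,1\}$.

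The two surgered knots have the Alexander polynomials of $T(l,c)$ and $T(l,c')$. Their values of $a_2$ are $v=(l^2-1)(c^2-1)/24$ and $v'=(l^2-1)(c'^2-1)/24$. Computing $\lambda(Y_0)$ twice by (3) gives
$$\delta E(p)=24\left(\frac{q'v'-qv}p+\pi-\pi'\right)=(l^2-1)\left(\frac\delta p-k\right)+24(\pi-\pi'),$$
where
$$k=\frac{qc^2-q'c'^2}p=\frac{\alpha c-\beta c'}l=\frac{q'\alpha^2-q\beta^2}N\in\mathbb Z.$$
We obtain $E(p)\ge0$ in the following cases.

- If $\pi=\pi'=0$, then either $c=1$ and $v=0$, or $\alpha=1$ and $k<0$.
- If $\pi=\pi'=1$, then $k=0$.
- If $\pi=1$ and $\pi'=0$, then $k<30/l^2$ with $l\in\{2,3,5\}$, so $(l^2-1)k\le24$.

It remains to treat $\pi=0$, $\pi'=1$. Suppose $c\ge2$. Then $\alpha=1$, $-7\le k<0$, and $q'c'=qc\beta+ek$. Since $q>q'$ and $q\ge8$, this forces $c\beta\le c'$. So $(c,\beta,c',l)=(2,2,5,3)$, and $k$ is not an integer.

Thus $c=1$. Then $\delta\equiv q'(c'^2-1)\pmod p$, and $E(p)=-24t/(p\delta)$ with $t=p-q'v'$. If $\beta=2$, then $t=-(q'+e)/2<0$. The other possibilities are:

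| $\beta$ | $p$ | $q'$ | least positive residue of $\delta$ mod $p$ |
|---|---|---|---|
| $5$ | $6t+e$ | $5t+e$ | $3t+e$ or $4t+2e$ |
| $3$ | $10t+3e$ | $3t+e$ | $2t+3e$ or $9t+3e$ |

In both rows, $q'\ge6$ gives $t\le\delta$ and $24t\le p\delta$, as required. ∎

*Proof of Proposition 4.* We induct on $p$. If $p=1$ or $l\equiv\pm1$, then $E(p)=0$. So take a reduced matching with $l\ge2$. By (10) and Lemmas 6 and 7, we may assume that $p$ is not special and that $lq<p$. Lemma 5 gives a matching with modulus $N<lq$. If $N=1$, then $E(p)>0$ by (9).

Otherwise choose $l_1\equiv\pm l\pmod N$ with $1\le l_1\le N/2$. If $l_1=l$, Lemma 6 applies to the new matching. Then the original $\Sigma$ is collinear by Lemma 5, and Lemma 7 finishes the proof.

If $l_1<l$, put $N_1=(l_1^2qq'-1)/N<p$. Then $E(N_1)\ge-1$: this follows from (10) if $N$ is special, and from Lemma 5 and induction if it is not. Applying (9) twice,
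$$E(p)-E(N_1)=\frac{l^2-l_1^2}N+N\left(\frac{l^2-1}{l^2qq'-1}-\frac{l_1^2-1}{l_1^2qq'-1}\right).$$
The first term is a positive integer and the second is positive. So $E(p)>0$. ∎

## 5. Slopes of opposite signs

Suppose that $K$ is nontrivial and $K(p/q)\cong\bar K(p/q')$ with $q>q'$. By (3),
$$E(p)=-24a_2/p.\tag{13}$$

**Lemma 8.** *We have $\hat\nu\ge1$, and there is an integer $n$ with $\delta n=\min(p,q\hat\nu)$ and $a_2\ge n\ge2$.*

*Proof.* By (4), $q\hat r+|p-q\hat\nu|=q'\hat r+|p+q'\hat\nu|$. This is impossible for $\hat\nu\le0$. For $\hat\nu\geq1$ it reads $\delta n=\min(p,q\hat\nu)$, where $n=(\hat r+\hat\nu)/2$. Also $\dim\widehat{HF}(\bar K(1))=2n+1$. So $n$ is a positive integer and $\dim HF_{\rm red}(\bar K(1))\ge n$.

We show that this reduced group is supported in even degree. Parity is always measured relative to the tower. Let $o(K)$ be the dimension of the odd part of $\bigoplus_sH_*(A_s^+)$, where $A_s^+$ are the complexes in the mapping cone formula [OS2].

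For a positive slope with denominator $q$, the group $HF^+$ is the kernel of a surjection from $q$ copies of $\bigoplus_sH_*(A_s^+)$ to a sum of towers [NW]. Odd elements map to zero. Hence the odd part of $HF_{\rm red}(K(p/q))$ has dimension $q\,o(K)$.

For slope $-1$, the cokernel of the corresponding map is nonzero and $U$-divisible. So it is the tower of $HF^+(K(-1))$, and $HF_{\rm red}(K(-1))$ is the kernel, with parity shifted. Its even part thus has dimension $o(K)$. Orientation reversal exchanges the parities of $HF_{\rm red}$, and $-K(-1)=\bar K(1)$. Therefore $o(\bar K)=o(K)$.

The homeomorphism now gives $q\,o(K)=q'o(K)$, so $o(\bar K)=o(K)=0$. By [OS1, Theorem 1.3],
$$a_2=\lambda(\bar K(1))=\chi\big(HF_{\rm red}(\bar K(1))\big)+V_0(\bar K)\ge n.$$
Finally, $n=1$ would give $\delta=p$, since $\delta<q$. Then $E(p)=0$, contradicting (13). ∎

**Lemma 9.** *We have $q'\ge6$ and $q\ge8$.*

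*Proof.* Suppose that $q'\le5$ or $(q,q')=(7,6)$. By (2) and (13),
$$\frac{24a_2-1}p+\frac{p^2+1}{pqq'}=\frac{D(p,q')-D(p,q)}\delta\le1+\frac{2q'-6+2/q+2/q'}\delta.\tag{14}$$

*The case $\delta n=p$.* Multiplying (14) by $\delta$ gives
$$23.5+\frac{n\delta^2}{qq'}<D(p,q')-D(p,q)\le q+q'-3.$$
So $q+q'\ge27$, whence $q'\le5$ and $q\ge22$. As $\delta^2/q>q-2q'$, the inequality fails if $n\ge q'$. Otherwise $k=nq'$ lies in $[6,20]$ and $p\equiv-k\pmod q$. Reciprocity for $D(k,q)$ then bounds the middle expression by $q/6+18$. The left side exceeds $19.5+2q/5$, a contradiction.

*The case $\delta n=q\hat\nu$.* Put $h=\gcd(q,q')$, so that $a_2\ge n\ge q/h$. By the arithmetic–geometric mean inequality, the left side of (14) exceeds $\sqrt{94/(hq')}$. The right side is at most:

- $2.2$ if $q'\le3$;
- $1+2.9/h$ if $q'=4$;
- $1.92$ if $q'=h=5$;
- $3.4$ if $q'=5$, $h=1$ and $\delta\ge2$.

Each bound is too small. So $(q,q')$ is $(6,5)$ or $(7,6)$, and $a_2\ge q$. With $T=qq'(D(p,q')-D(p,q))$, equation (14) becomes
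$$24qq'a_2=p(T-p)+qq'-1.$$

For $(6,5)$ we have $T\in\pm100+\{0,\pm72\}$. The bound $a_2\ge6$ forces $T=172$, so $p\equiv11\pmod{30}$. Integrality of $a_2$ leaves $p=71,101$.

For $(7,6)$ we have $T\in\pm140+\{\pm36,\pm180\}$. The bound $a_2\ge7$ forces $T=176$ or $T=320$. The first gives $p=61,115$. The second gives $p\equiv13\pmod{42}$, and then $p=139,181$.

Proposition 3 provides a matching in each case. This excludes $p=115$, since $42$ is not a square modulo $5$. The other five values are prime, so they determine $l$.

If $l$ is even and $H\le l-3$, then $1/2\in A$. So $lq$ must lie within $l+H'<l+p/q'$ of an odd multiple of $p$. This test fails in every row below. In the last two rows we first descend by Lemma 5, and then apply the test with $q$ and $q'$ exchanged.

| $(q,q')$ | modulus | $l$ | distance | must be less than |
|---|---|---|---|---|
| $(6,5)$ | $71$ | $20$ | $49$ | $35$ |
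| $(7,6)$ | $139$ | $42$ | $123$ | $66$ |
| $(7,6)$ | $181$ | $46$ | $141$ | $77$ |
| $(6,5)$ | $101\to19$ | $8$ | $17$ | $12$ |
| $(7,6)$ | $61\to11$ | $4$ | $9$ | $6$ |

This proves the lemma. ∎

Propositions 3 and 4 now give $E(p)\ge-24/p$. Equation (13) and Lemma 8 give $E(p)\le-48/p$. So slopes of opposite signs do not occur in Theorem 1.

## 6. Slopes of the same sign

Suppose that $K$ is nontrivial and $K(p/q)\cong-K(p/q')$ with $q>q'\ge1$. By [OS2], $K$ is an L-space knot, and $r=p/q\ge2g-1$, where $g$ is its genus. If $g\le2$, then $K$ is $T(2,3)$ or $T(2,5)$ by [Gh, FRW], and the torus knot classification applies. So assume $g\ge3$.

**Proposition 10.** *Put $n=2g+1$. Then $\Delta_K=\Delta_{T(2,n)}$, and for some odd $k$ we have $p=n^2k$, $2q=nk+1$ and $2q'=nk-1$.*

*Proof.* For an L-space knot, the $V_j$ are the torsion coefficients of $\Delta_K$, and $V_j>0$ exactly when $j<g$ [OS2]. So both surgeries have the same sign sequence, of height $H=2g-1<p/2$, and $F_1$ lists the coefficients of $\Delta_K$. Proposition 3 gives a reduced $(-1)$-matching in which $\psi$ permutes $A$.

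**Step 1: a lower bound for the slope.** Put $R=\lceil r\rceil$. The continued fraction of a positive slope gives a positive definite 2-handlebody bounded by the surgery. Remove the trace of $R$-surgery from the handlebody for $p/q$, glue on the handlebody for $p/q'$, and reverse orientation. The result is simply connected and negative definite, with boundary $K(R)$.

For an L-space knot with such a filling, Greene [Gr, Theorem 1.1] proves $2g\le R-\sqrt R$. Hence $R\ge9$ and
$$r>H+3\ge8.\tag{15}$$

**Step 2: $l\ge2$ and $q'\ge2$.** If $l=1$, then $D(q,p)+D(q',p)=0$. So (3) gives $a_2=0$, whereas $a_2=\sum_{j\in\mathbb Z}V_{|j|}>0$.

Suppose $q'=1$, so that $x=-ly$. By (5), the values of $f$ at the labels $g$ and $g+l$ of the second surgery differ by $l(p-H-1-l)/2p$. By (7), $|\partial_xf|\le(p+H)/2p$. Thus
$$l(p-H-1-l)\le p+H.$$
If $l\ge3$, both factors are at least $3$ by (15). The product is then at least $3(p-H-4)>p+H$. So $l=2$ and $p\mid4q+1$, contradicting (15).

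**Step 3: a second mixed difference.** Let $u$ be the distance from $lq$ to $p\mathbb Z$. Then $q'u^2\equiv-q\pmod p$, so $u\ge2$ by (15). We claim that
$$u+H+l\ge p\qquad\text{or}\qquad(\min(u,q)-1)\,l\le H+u.\tag{16}$$

Put $h=\partial_zf$, using the labels of the first surgery. By (5) and (15), $h(i)=(2i+1+p)/2p$ for $q(g-1)\le i<qg$, and $h$ attains its maximum at $qg-1$. Hence $\partial_{ux}h(i)\ne u/p$ for the $\min(u,q)$ consecutive labels ending at $qg-1$.

Now $ux=\pm y$ and $z=\pm uw$. By (8) for the second surgery, $\partial_{ux}h$ is a translate of $u/p-F_u(s')$; the sign is determined by reduction modulo $1$. Adding $x=-lw$ changes $s'$ by $-l$ modulo $p$. So the support of $F_u$, which has diameter $H+u$, contains a progression modulo $p$ with $\min(u,q)$ terms and step $l$. If $H+u<p-l$, this is a progression in $\mathbb R$. That proves (16).

When $u\le q$, the second alternative in (16) implies $l\le H+2$. We will also use the following relations. Writing $b(s)=b(\psi^{-1}(s),s)$ and $e(s)=qb(s)-q'a(s)$, we have
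$$\psi(s)=lqs-pa(s),\qquad\psi^{-1}(s)=pb(s)-lq's,\qquad q'\psi(s)+q\psi^{-1}(s)=p\,e(s).\tag{17}$$

**Step 4: $lq<p$.** Suppose $lq>p$. Then $l\ge H+4$, so (F3) applies with $m\ge3$. The second alternative in (16) fails for $u\le q$. For $u>q$ it would give $p\le H+l$, because $u\le lq-p$. Therefore $u+H+l\ge p$.

First let $q\ge6$, and put $c=p-2u\ge1$. Then $c\le2(H+l)-p<p-H-l$. Up to an overall sign, $\psi$ therefore changes by exactly $-c$ over two steps in the middle. Its consecutive differences there alternate between $u$ and $u-p$. Sum at least $m-3$ consecutive differences, beginning and ending with $u-p$. This gives
$$p+(m-3)c\le2(H+l).$$
If $c\ge2$, then $p\le4H+8$. If $c=1$, then $p\mid4q+q'$. Both contradict (15).

Now let $q\le5$. Then $m\ge q$. This is clear for $q=3$, and for $q\ge4$ we have $m+1\ge p/2-2H>3q/2$.

If $(q,q')\neq(5,3)$, then $p$ is odd, and the numerator and denominator of $q/q'$ in lowest terms have opposite parity. The set $2A\bmod p$ is invariant under multiplication by $-1$ and by $lq$, hence by $q/q'$. But an integer in $[1,m]$ belongs to this set exactly when it has the parity of $l-1$, since $p-m>H+l$. This is a contradiction.

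If $(q,q')=(5,3)$, then $m\geq7$ and $e$ is integer valued. Let $s$ run over five consecutive points of the middle with $|s|\le5/2$. The integers $(3s+5\psi^{-2}(s))/p$ then meet all residues modulo $5$, so one has absolute value at least $2$. This gives $H+l\ge\frac45p-3$. But (15) gives $H+l<\frac7{10}p-3$.

**Step 5: bounds for $a$ and $e$.** We claim that $(2q-1)l\le p+H$. This is clear if $2lq\le p$. Otherwise $u=p-lq$ and $(q-1)l>r>H$, so the second alternative in (16) holds. If $u\le q$, then $l\ge r-1>H+2$, which is impossible. So $u>q$, and (16) is the claim.

It follows that $(q+q')(H+l)<3p$, so $|e|<3/2$. It also follows that $\gamma=lq/p<\min(4/5,l/8)$. Put $T=\gamma S+S/p$, so that $|a|\le T$. By (15) and $q\geq3$,
$$2T<l+\gamma(l-3)+\frac13\left(1+\frac{l-3}r\right).$$
Thus $T<3/2$ for $l=2$, and $T<2$ for $l=3$. For $l\ge4$ we get $T<l-3/2$, because $(l-3)(1-\gamma)\ge(1+\gamma)/3$.

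Let $t=1$ for odd $l$ and $t=1/2$ for even $l$. Since $a$ meets every residue class and $T<l-t$, it takes the value $t$. For even $l\ge4$ it also takes the value $3/2$.

**Step 6: conclusion.** Suppose $e$ is integer valued, and let $s_*$ be the least positive element of $A$. By minimality, $q's_*+q\psi^{-2}(s_*)\ne0$. So (17) gives $qs_*>p-qS$. Every positive $s\in A$ then has
$$a(s)\ge\gamma s_*-S/p>l-T>t.$$
For $s\le0$ we have $a(s)<1/2$. So $a$ misses $t$, a contradiction.

Hence $l$ is even and $e=\pm1/2$. For $s>0$, the numbers $b(s)$ and $a(s)$ are the half-integers nearest to $lq's/p$ and $lqs/p$. So $1/2\le b(s)\le a(s)$. A point with $a=1/2$ now gives $\delta=1$. A point with $a=3/2$ would give $e=3/2$ or $e=1/2-q'$, and both are impossible. Therefore $l=2$, and $a(s)=b(s)=1/2$ for all positive $s\in A$.

By (17), $\psi(s)+\psi^{-1}(s)=2s$. So each $\psi$-orbit is a periodic arithmetic progression, and $\psi$ is the identity. Then (17) gives $A=\{\pm S\}$ and $p=2S(2q-1)$. Here $2S=H+2=n$, so
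$$(t^{1/2}+t^{-1/2})\Delta_K(t)=t^{n/2}+t^{-n/2}.$$
Finally, $p=n(q+q')$ divides $4qq'+1=(q+q')^2$. Hence $q+q'=nk$ with $k$ odd. ∎

## 7. Identifying the knot

We keep the setting of Proposition 10, so $n\ge7$ and $p\ge49$. Put $Y=K(p/q)$.

**Lemma 11.** *$Y$ is not hyperbolic.*

*Proof.* Suppose it is, and let $\rho:\pi_1(Y)\to SL_2(\mathbb C)$ lift the holonomy. The two surgery cores $\kappa,\kappa'\subset Y$ represent the generators $x,y$ of $H_1(Y)$. So $\rho(\kappa)$ and $\rho(\kappa')$ have no eigenvalues on the unit circle.

For a character $\chi$ of $H_1(Y)$, put $\omega=\chi(-w)$ and $\zeta=\chi(z)$. Since $x=-2w$ and $y=2z$,
$$\chi(x)=\omega^2,\qquad\chi(y)=\zeta^2,\qquad\zeta=\omega^{nk+1}.$$

We compute the Reidemeister torsion of $(Y,\rho\otimes\chi)$ in two ways, setting it equal to zero when the complex is not acyclic. See [Tu] for the standard properties used.

The knot $K$ is fibred [Ni]. Its fibre group maps onto a finite index subgroup of $\pi_1(Y)$, on which $\rho$ is irreducible. So the twisted homology of the fibre is concentrated in degree one, where it has dimension $2(2g-1)=2n-4$. Up to a monomial, the torsion of the knot exterior is therefore $P(\zeta)$, where $P$ is the characteristic polynomial of the monodromy on this space. It has degree $2n-4$, and $P(0)\neq0$.

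Filling divides the torsion by $\det(1-\omega^2\rho(\kappa))\neq0$. The second surgery gives a similar expression with a polynomial $P'$. Put
$$Q(t)=t^{-n}P(t)\det(1-t^2\rho(\kappa')),\qquad Q'(t)=t^{-n}P'(t)\det(1-t^2\rho(\kappa)).$$
Both have extreme exponents $\pm n$. By invariance of torsion, there are $C\ne0$ and $h\in\mathbb Z$, independent of $\chi$, such that
$$Q(\omega^{nk+1})=C\omega^hQ'(\omega)\qquad\text{whenever }\omega^p=1.$$

So each exponent $s$ of $Q$ satisfies $(nk+1)s-h\equiv s'\pmod{n^2k}$ for some $|s'|\le n$. Taking $s=\pm n$ and using $p>4n$ gives $h\equiv0$. Then $s'-s=nkj$, with $j\equiv s\pmod n$ and $k|j|\le2$. It follows that
$$s\in\{0,\ \pm(n-1),\ \pm n\}.$$
Hence the odd part of $Q$ is $c_+t^n+c_-t^{-n}$ with $c_\pm\neq0$. All its roots have the same modulus.

The factor $\det(1-t^2\rho(\kappa'))$ is even in $t$, so it divides the odd part of $Q$. But it has roots both inside and outside the unit circle. This is a contradiction. ∎

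*Completion of the proof of Theorem 1.* Exceptional slopes on a hyperbolic knot have distance at most $8$ [LM]. Our two slopes have distance $p\geq49$. By Lemma 11, $K$ is not hyperbolic.

Next we compute the signature. By [IIS1, Theorem 2.1], a pair $K(p/q)\cong-K(p/q')$ satisfies
$$\sum_{\omega^p=1}\sigma_\omega(K)=-4(q+q')a_2(K).$$
This applies to both $K$ and $T=T(2,n)$, so their signature sums agree. Their common Alexander polynomial has simple roots, none of which is a $p$-th root of unity. Along the upper semicircle, $\sigma_\omega(K)$ jumps by $\pm2$ at each root, while $\sigma_\omega(T)$ always jumps by $-2$.

Thus $\sigma_\omega(K)\ge\sigma_\omega(T)$ at every $p$-th root of unity, and equality holds termwise. In particular, $\sigma_\omega(K)=-2g$ at $\omega=e^{\pi i(p-1)/p}$.

Suppose $K$ is a satellite, with companion $C$, winding number $w$, and pattern knot $K_0\subset S^3$. Satellite L-space knots have braided patterns [BM], so $w\ge2$. (That result uses the L-space gluing theorem of [HRW].) Litherland's formula [Li] says that $\sigma_\omega(K)=\sigma_\omega(K_0)+\sigma_{\omega^w}(C)$. It gives $g\le g(K_0)+g(C)$. This contradicts Schubert's inequality $g\ge g(K_0)+w\,g(C)$.

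So $K$ is a torus knot. It is a positive L-space knot with the Alexander polynomial of $T(2,n)$, hence $K=T(2,n)$. By Proposition 10, the slopes are those of (1). Together with §5 and the known examples, this proves Theorem 1. ∎
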